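\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{claim}{Claim}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The No-Tilt Theorem in Arbitrary Genus]{The No-Tilt Theorem for Minimal Surfaces in $3$-manifolds with Locally Bounded Area and Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
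White showed that where embedded minimal surfaces with locally bounded area and genus fail to converge smoothly, they have a non-flat blow-up whose ends are parallel to the tangent plane of the limit. We prove this with no bound on the genus, the blow-up being a stationary varifold. If the limit has multiplicity two, the blow-up is a catenoid. In every higher multiplicity, it can be singular.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we remove the genus bound from the blow-up analysis in White's compactness theorem~\cite{Whi18}. We call a stationary varifold $M'$ in $\RR^3$ \emph{non-flat} if it is not a union of planes. We say that its \emph{ends are parallel} to a plane $P$ if $\lambda M'$ converges to a multiple of $P$ as $\lambda\to0$. The following theorem summarizes our results.

\begin{theorem}\label{summary}
Let $g_i$ be Riemannian metrics on an open set $\Omega\subset\RR^3$ that converge smoothly to a metric $g$. Let $M_i\subset\Omega$ be properly embedded $g_i$-minimal surfaces, of arbitrary genus, with locally uniformly bounded areas. Pass to a subsequence converging to a stationary integral varifold $M$. Suppose that $p_i\in M_i$ converges to $p\in\Omega$, and that some tangent cone to $M$ at $p$ is a plane $P$ with multiplicity $m$. Then, along a further subsequence, either
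\[
  \Tan(M_i,p_i)\to P,
\]
or there are $\lambda_i\to\infty$ such that $\lambda_i(M_i-p_i)$ converges to a non-flat, $g(p)$-stationary integral varifold $M'$ whose ends are parallel to $P$.

If $m=2$, then $M'$ is a catenoid, and the convergence to $M'$ is smooth with multiplicity one. For every $m\ge3$, there are examples in which the first alternative fails and no blow-up about the $p_i$ is a smooth non-flat surface.
\end{theorem}

If the genus is locally bounded, then $M$ is smooth and every non-flat blow-up is a smooth, multiplicity one limit of finite total curvature \cite[Theorems~2.1 and~2.2]{Whi18}. In that case the dichotomy above is the second half of \cite[Theorem~1.1]{Whi18}. The first half of that theorem does need the genus bound: shrinking Scherk surfaces have a singular limit, and a limit with multiplicity two can be unstable~\cite{KY10}. Our hypothesis on $p$ holds at all regular points of $M$, and indeed outside a set of Hausdorff dimension at most one~\cite{Whi97}.

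Buzano and Sharp~\cite{BS18} proved that the ends are parallel for hypersurfaces with bounded area and index. Their proof and White's rely on the fact that, between the scale of $M$ and the scale of a bubble, the surfaces consist of graphs over annuli. Without a genus bound there can be handles at every intermediate scale. Over that unbounded range of scales the surface might turn slowly, or its sheets might slowly open into a non-planar cone. This difficulty is present even when $M$ and $M'$ are known to be smooth.

Near planes of multiplicity two, Becker-Kahn, Minter and Wickramasekera~\cite{BMW25} control the tilt under a topological hypothesis that excludes necks. Bi~\cite{Bi26} has shown that the only connected, properly embedded minimal surfaces in $\RR^3$ with density two at infinity are catenoids and singly periodic Scherk surfaces. We use that theorem to identify $M'$ when $m=2$. What is new in that case is that Scherk surfaces and tilted catenoids cannot occur. It follows that all embedded minimal surfaces close to twice a closed minimal surface have the shape of the doublings constructed in~\cite{KY10}, \cite{KM23} and~\cite{CS25}; see Corollary~\ref{doubling}.

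Most of the paper (Sections~\ref{sheets}--\ref{loj-proof}) is devoted to a \L ojasiewicz inequality for stationary integral varifolds near a plane of any multiplicity. The use of such inequalities to prevent slow drift is due to Simon~\cite{Sim83}, whose method requires a smooth link of multiplicity one. We show instead that a typical spherical cross section is very close to an almost balanced polygon with a bounded number of sides, and we prove the inequality for polygons. The bound on the number of sides was suggested by the finiteness of the number of collisions of elastic particles (see~\cite{Vas79}).

We do not treat points at which $M$ has no planar tangent cone. The method is two-dimensional, and it would be interesting to know what happens for hypersurfaces of higher dimension.

\section{The Main Theorems}

In this section $g_i\to g$ are as in Theorem~\ref{summary}, and the $M_i$ are $g_i$-stationary integral $2$-varifolds converging to $M$. They need not be smooth or embedded unless we say so. We assume that $p_i\in\spt M_i$ converges to $p$, and that $mP$ is a tangent cone to $M$ at $p$. A \emph{blow-up} is a subsequential limit of $\lambda_i(M_i-p_i)$, where $\lambda_i\to\infty$. By monotonicity and Allard's compactness theorem~\cite{All72}, blow-ups exist. They are $g(p)$-stationary integral varifolds with density at most $m$ at infinity.

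\begin{theorem}[No-Tilt Theorem]\label{no-tilt}
Let $M'=\lim\lambda_i(M_i-p_i)$ be a blow-up. Then at least one of the following holds:
\begin{enumerate}
\item The ends of $M'$ are parallel to $P$.
\item Along a subsequence, there are $\lambda_i'\to\infty$ with $\lambda_i'/\lambda_i\to0$ such that $\lambda_i'(M_i-p_i)$ converges to a non-flat varifold whose ends are parallel to $P$.
\end{enumerate}
There is an $\eps_m>0$, depending only on $m$, such that {\rm(1)} holds whenever the density of $M'$ at infinity exceeds $m-\eps_m$.
\end{theorem}

We prove this in Section~\ref{no-tilt-proof}. For embedded surfaces of bounded genus, the convergence in (2) is smooth with multiplicity one, which forces $M'$ to be a multiplicity one plane. Thus we recover \cite[Theorem~2.3]{Whi18}.

\begin{theorem}\label{nonflat}
Suppose that the $M_i$ are smooth embedded surfaces and that $\Tan(M_i,p_i)$ does not converge to $P$. Then some blow-up is non-flat and has ends parallel to $P$.
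\end{theorem}

\begin{proof}
We may assume that $\Tan(M_i,p_i)\to P'\ne P$. If $\lambda_i\to\infty$ fast enough, then $\lambda_i(M_i-p_i)\to P'$. For this blow-up, alternative (2) of Theorem~\ref{no-tilt} must hold.
\end{proof}

\begin{theorem}[Catenoid Theorem]\label{catenoid}
Suppose that the $M_i$ are smooth, properly embedded surfaces and that $m=2$. Then every blow-up is one of the following:
\begin{enumerate}
\item a multiplicity one plane,
\item a multiplicity one catenoid with ends parallel to $P$, or
\item two planes (counting multiplicity) parallel to $P$.
\end{enumerate}
In the first two cases the convergence is smooth.
\end{theorem}

\begin{proof}
By Theorem~\ref{no-tilt} and Allard's regularity theorem, it suffices to show that a non-flat blow-up $M'$ with ends parallel to $P$ is a multiplicity one catenoid.

Since $M'$ is not a plane, its tangent cone at infinity is $2P$. Since it is not a translate of $2P$, its density is less than $2$ everywhere. By~\cite{AA76}, the link of any tangent cone to $M'$ is therefore a multiplicity one geodesic net whose vertices are triple junctions. If there were a vertex, then three half-planes meeting along a line would be a limit of rescalings of the $M_i$. By Allard's theorem, a small circle around the line would meet those surfaces transversely in exactly three points. That is impossible for a properly embedded surface in a ball.

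Hence all tangent cones are multiplicity one planes, and $M'$ is smooth and properly embedded. It is connected, since otherwise each component would have density one at infinity and be a plane. By Bi's theorem quoted in the introduction, $M'$ is a catenoid or a Scherk surface. The tangent cone at infinity of a Scherk surface consists of two distinct planes, so $M'$ is a catenoid.
\end{proof}

\begin{corollary}\label{doubling}
Let $\Sigma$ be a closed, connected, embedded minimal surface in a closed Riemannian $3$-manifold. Let $M_i$ be closed embedded minimal surfaces converging as varifolds to $2\Sigma$. Then for large $i$ there are $n_i\ge0$ disjoint closed disks in $\Sigma$ such that the nearest point projection $M_i\to\Sigma$ misses their interiors, folds along their boundaries, and is a two-sheeted covering elsewhere. In particular,
\[
 \chi(M_i)=2\chi(\Sigma)-2n_i.
\]
After rescaling about any sequence of fold curves, the $M_i$ subconverge smoothly to a catenoid whose axis is normal to $\Sigma$.
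\end{corollary}

\begin{proof}
Let $p_i$ be any critical points of the projection. By Theorems~\ref{nonflat} and~\ref{catenoid}, some blow-up about the $p_i$ is a catenoid with axis normal to $\Sigma$, and the origin is on its waist. Folds are stable, so $p_i$ lies on a fold curve whose image bounds a nearly round disk $D_i$. The neck covers $2D_i\setminus D_i$ twice.

Suppose that some other point of $M_i$ lies over $2D_i$. Its distance $d_i\to0$ from $p_i$ is much larger than the neck. By monotonicity, the blow-up with $\lambda_i=1/d_i$ has density two at the origin, so it is twice the tangent plane to $\Sigma$. But it contains a nonzero point of the normal line, a contradiction.

Thus the disks are disjoint. Over their connected complement the projection is a covering, and it has degree two near the disks. If there are no disks, then the tangent planes converge uniformly, and the degree is two because the areas converge.
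\end{proof}

\begin{example}\label{example}
Suitably normalized, the three-ended Costa--Hoffman--Meeks surfaces $N_i$ converge, as the genus tends to infinity, to the union $N$ of a catenoid and the plane $P$ of its waist. The convergence is smooth away from the waist~\cite{HM90}. Let $x_i\in N_i$ approach the waist along the catenoid, let $\eps_i\to0$, and put $M_i=\eps_i(N_i-x_i)$ and $p_i=0$.

If $x_i$ and $\eps_i$ converge slowly enough, then $M_i\to3P$, the planes $\Tan(M_i,0)$ become perpendicular to $P$, and every blow-up is also a limit of rescalings of $N$. So the blow-ups are $3P$, copies of $N$, pairs of transverse planes, and single planes. None is a smooth non-flat surface. For $m>3$, restrict to the unit ball and add $m-3$ disks parallel to $P$, at heights tending slowly to $0$.
\end{example}

Theorem~\ref{summary} follows from Theorems~\ref{nonflat} and~\ref{catenoid} and Example~\ref{example}.

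\section{The Annulus Lemma}

From now on $P$ is the horizontal plane. We regard an integral $2$-varifold $V$ as a set with multiplicities, and measure it with the Euclidean metric $g_0$. Let $\nu$ be its unit normal, and put
\begin{gather*}
 t=\log|x|,\qquad \omega=x/|x|,\qquad \nu_0=\nu\cdot\omega,\qquad T=\nu\times\omega,\\
 \mu=|x|^{-2}\|V\|,\qquad \Theta(r)=\|V\|(\BB(0,r))/(\pi r^2).
\end{gather*}
Suppose that $V$ is $g_0$-stationary. Let $Y$ be a tangent vector field on $S^2$, and let $\chi(t)$ and $f(t,\omega)$ have compact support. The first variation formula for the fields $\chi Y/|x|$ and $f\omega/|x|$ gives
\begin{align}
 \int\chi\,\nabla Y(T,T)\,d\mu&=\int\big((\chi'-2\chi)\,\nu_0\,Y\cdot\nu-\chi\,\nu_0^2\Div Y\big)\,d\mu,\label{eq:angular}\\
 \int f_t\,d\mu&=\int\big(\nu_0\,\nabla f\cdot\nu+(f_t-2f)\,\nu_0^2\big)\,d\mu,\label{eq:radial}
\end{align}
where $\nabla$ and $\Div$ are taken on $S^2$. If $V$ is $g$-stationary instead, then the first variation formula for a field $X$ holds with an error of at most
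\begin{equation}\label{eq:error}
 C\int\big(|g-g_0|\,|DX|+|Dg|\,|X|\big)\,d\|V\|.
\end{equation}

The following inequality is proved in Sections~\ref{sheets}--\ref{loj-proof}. We use the smooth topology on metrics and the weak topology on varifolds.

\begin{theorem}[\L ojasiewicz Inequality]\label{loj}
For each $m$ there are $\gamma\in(0,1)$ and an open neighborhood $\mathcal U$ of $(g_0,mP)$ with the following property. Suppose that $V$ is a $g$-stationary integral varifold in $\BB(0,e^{10})$, that $(g,V)\in\mathcal U$, and that $\delta>0$ satisfies
\[
 \int_{|t|<5}\nu_0^2\,d\mu\le\delta^2,\qquad \|g-g_0\|_{C^1}\le\delta^{10}.
\]
Then $|\Theta(1)-m|\le\delta^{1+\gamma}$.
\end{theorem}

It gives a substitute for the Annulus Lemma of~\cite{Whi18} that requires no graphs.

\begin{lemma}[Annulus Lemma]\label{annulus}
There is an $\eps_m\in(0,1)$ with the following property. Let $g_i$ be smoothly convergent metrics near $0$ with $g_i(0)=g_0$, and let $V_i$ be $g_i$-stationary integral varifolds. Suppose that $0<r_i\le R_i\to0$, that $V_i/R_i\to mP$ in $\RR^3$, and that
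\[
 \liminf\Theta_i(r_i)\ge m-\eps_m.
\]
If $s_i\le R_i$ and $s_i/r_i\to\infty$, then $V_i/s_i\to mP$.
\end{lemma}

\begin{proof}
We drop the index $i$. Fix a bump function $\chi\ge0$ on $(-1,1)$, and put
\begin{align*}
 \Phi(\tau)&=\int\chi(t-\tau)\,(\omega\cdot\ee_3)^2\,d\mu,\\
 W(\tau)&=\Theta(0+)-m+\frac1\pi\int_{t<\tau}\nu_0^2\,d\mu+e^{\tau/10}.
\end{align*}
The function $W$ is increasing. By the monotonicity formula and~\eqref{eq:error},
\[
 W(\tau)=\Theta(e^\tau)-m+e^{\tau/10}+O(e^\tau).
\]
Let $\tau_k=\log R-5k$ and $\delta_k^2=\pi(W(\tau_{k-1})-W(\tau_{k+1}))$. We consider the $k\ge0$ with $\tau_k\ge\log s-5$. For these, $\delta_k^2\le\pi\eps_m+o(1)$. By~\eqref{eq:radial},
\begin{equation}\label{eq:drift}
 |\Phi(\tau)-\Phi(\tau_k)|\le C\delta_k\qquad\text{if $|\tau-\tau_k|\le3$}.
\end{equation}

By compactness, there is an $\eps>0$ such that $\mathcal U$ contains every $g_0$-stationary integral varifold in $\RR^3$ with $\Phi(0)\le\eps$ and with $m-\eps\le\Theta\le m$ at all radii. We take $\eps_m<\eps$. Then for large $i$, Theorem~\ref{loj} applies to $e^{-\tau_k}V$ and $\delta_k$ whenever $\Phi(\tau_k)\le\eps$. (The hypothesis on the metric holds because $\delta_k^{10}\ge c\,e^{\tau_k/2}$.) It gives
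\begin{equation}\label{eq:W}
 |W(\tau_k)|\le C\delta_k^{1+\gamma}.
\end{equation}

Suppose that~\eqref{eq:W} holds for all $k\le l$, and consider those $k\le l$ with $d\le\delta_k<2d$. Except for the first and the last of them, they satisfy $|W(\tau_{k\pm1})|\le Cd^{1+\gamma}$, since $W$ is monotone. So there are at most $2+Cd^{\gamma-1}$ of them. Summing over dyadic $d$ gives $\sum_{k\le l}\delta_k\le C\max_k\delta_k^\gamma$. Since $\Phi(\tau_0)\to0$, it follows from~\eqref{eq:drift} that
\begin{equation}\label{eq:Phi}
 \Phi\le o(1)+C\max_k\delta_k^{\gamma}\qquad\text{on $[\tau_{l+1},\tau_0]$},
\end{equation}
as long as $l+1$ is in the range considered. If $\eps_m$ is small, the right side is less than $\eps$. By induction on $l$, \eqref{eq:W} and~\eqref{eq:Phi} hold in the whole range.

Now apply this with $s'=\sqrt{rs}$ in place of $s$. Since $s/s'\to\infty$, we can choose $k$ in the larger range so that $e^{\tau_k}/s\to0$ and $\delta_k\to0$. Then $W(\tau_k)\to0$ by~\eqref{eq:W}. Hence $\max_k\delta_k\to0$ in the original range, and every limit of $V/s$ is a cone of density $m$. By~\eqref{eq:Phi} the cone lies in $P$, so it is $mP$.
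\end{proof}

\section{Proof of the No-Tilt Theorem}\label{no-tilt-proof}

After a convergent sequence of affine changes of coordinates, we may assume that $p_i=0$, that $g_i(0)=g_0$, and that $P$ is horizontal. By a diagonal argument there are radii $R_i$ with
\begin{equation}\label{eq:R}
 R_i\to0,\qquad \lambda_iR_i\to\infty,\qquad M_i/R_i\to mP.
\end{equation}
We show by induction on $m$ that~\eqref{eq:R} implies the conclusion of Theorem~\ref{no-tilt}.

Let $r_i$ be the supremum of $1/\lambda_i$ and of the radii $r\le R_i$ for which $\Theta_i(r)\le m-\eps_m$. Then $r_i/R_i\to0$. Pass to a subsequence so that $M_i/r_i$ has a limit $M''$. Every tangent cone to $M''$ at infinity is a limit of $M_i/s_i$ for some $s_i\le R_i$ with $s_i/r_i\to\infty$. By Lemma~\ref{annulus}, applied with $2r_i$, that cone is $mP$. So the ends of $M''$ are parallel to $P$.

If $\lambda_ir_i$ has a bounded subsequence, then $M'$ is a dilate of $M''$, and (1) holds. Otherwise, monotonicity shows that the density of $M''$ at the origin and the density of $M'$ at infinity are both at most $m-\eps_m$. This proves the last assertion of the theorem, and it cannot happen if $m=1$.

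In this remaining case, (2) holds if $M''$ is non-flat. If $M''$ is a union of planes, they are horizontal, and the one through the origin has multiplicity $m'$ with $1\le m'<m$. Then~\eqref{eq:R} holds with $m'$ in place of $m$, for radii $R_i'$ such that $R_i'/r_i\to0$ slowly. The inductive hypothesis completes the proof.\qed

\section{Sheets of a Nearly Conical Varifold}\label{sheets}

Suppose that Theorem~\ref{loj} is false. Then there are $(g_i,V_i)\to(g_0,mP)$ and $\delta_i$ satisfying its hypotheses such that
\begin{equation}\label{eq:false}
 |\Theta_i(1)-m|>\delta_i^{1+1/i}.
\end{equation}
In particular $\delta_i\to0$.

Until the end of Section~\ref{loj-proof}, objects depend on $i$ unless they are called fixed. We suppress $i$, take it large, and pass to subsequences freely. We write $A\lesssim B$ for $A=O(B)$, $A\ll B$ for $A=o(B)$, and $A\asymp B$ for $A\lesssim B\lesssim A$. An estimate proved for every sequence of points or squares holds uniformly. The letter $C$ denotes constants depending only on $m$, and $n$ denotes a unit vector tending to $\ee_3$.

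By the Hardy--Littlewood maximal inequality, after dilating by a factor in $[1/e,e]$ we may assume that
\begin{equation}\label{eq:good}
 \int_{|t|<s}\nu_0^2\,d\mu\lesssim\delta^2s\qquad(0<s\le4).
\end{equation}
This changes $\Theta(1)$ by $O(\delta^2)$, which will not matter. Put
\[
 \Lambda=\log(1/\delta),\qquad\beta=\Lambda^2\delta,\qquad\eta=\Lambda^4\delta,\qquad s_0=s_0(t)=\beta|t|^{1/2}+\beta^2.
\]
Our test fields vary on scales larger than $\delta^2$. The errors~\eqref{eq:error}, which carry the factor $\delta^{10}$, are therefore smaller than the errors we display, and we omit them.

Let $\theta$ and $\varphi$ be longitude and latitude. We view $V$ as lying over the $(t,\theta)$-cylinder, with height $\varphi$; note that $\varphi\to0$ on $\spt V\cap\{|t|\le4\}$. The plane $n^\perp$ is the graph of a function $\varphi_n(\theta)$. For $q=(t,\theta)$, let $Q(q,s)$ be the open square with center $q$ and \emph{radius} (half-side) $s$. All squares lie in $\{|t|<2\}$. A square is \emph{admissible} if $s\ge s_0(t)$. We write $\mu(D)$ for the measure of the part of $V$ over $D$.

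The first lemma uses a weighted monotonicity formula of the kind introduced by Allard and Almgren~\cite{AA76}.

\begin{lemma}\label{flat}
\begin{enumerate}
\item If stationary integral $1$-varifolds in a planar domain converge to a union of horizontal segments, then the essential suprema of their slopes tend to $0$ on compact subsets.
\item If $x\in\spt V$, $|t(x)|\le2$, and $s_0(t(x))\lesssim s\ll1$, then every limit of $(V-x)/s$ is a union of horizontal planes.
\end{enumerate}
\end{lemma}

\begin{proof}
In the $(y,z)$-plane, let $\phi=(z^2+\eps^2y^2)^{1/2}$, with $\eps>0$ fixed. Let $\psi$ be a radially nonincreasing cutoff function on the unit disk, equal to $1$ near $0$. Put $\psi_r=\psi(\cdot/r)$, and let $S_r$ be the symmetric product $-d\psi_r\,d\phi$. Since $\phi$ is convex, the field $Y_r=(\psi_{2r}-\psi_r)\nabla\phi$ satisfies
\begin{equation}\label{eq:convex}
 \nabla Y_r(T,T)\ge S_r(T,T)-S_{2r}(T,T)
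\end{equation}
for every vector $T$. So on a stationary $1$-varifold with unit tangent $T$, the quantity $G(r)=\int S_r(T,T)$ satisfies $G(r)\le G(2r)$. For a line through the origin with multiplicity $k$, we have $G=2k\phi(T)$.

To prove (1), center the coordinates at points where the varifolds have tangent lines. At those points, $2|T\cdot\partial_z|\le G(r)$. For small fixed $r$, the right side converges to $2k\eps$, where $k$ is a multiplicity of the limit. Since $\eps$ is arbitrary, (1) follows.

In (2), the tangent planes of the limit contain the radial direction, by~\eqref{eq:good}. If almost all of them are horizontal, then the limit is invariant under horizontal translations and we are done. Otherwise, blow up the limit at a point with a non-horizontal tangent plane. A diagonal argument gives new $x$ and $s$ such that $(V-x)/s$ converges to a multiple of that plane, and such that
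\[
 \delta_s\le\Lambda^{-3/2}s,\qquad\text{where }\delta_r=\delta\,(|t(x)|+r)^{1/2}.
\]
Use stereographic coordinates $(y,z)$ on $S^2$ that are centered and isometric at $\omega(x)$, with horizontal $y$-axis. Let $\chi_r=r^{-1}\chi((t-t(x))/r)$, where $\chi\ge0$ is a bump function of integral one, and put
\[
 G(r)=\int\chi_r\,S_r(T,T)\,d\mu.
\]
Now~\eqref{eq:convex} holds up to $O(r)$. So~\eqref{eq:angular} and~\eqref{eq:good} give
\[
 G(r)\le\int\chi_r\,S_{2r}(T,T)\,d\mu+O(r+\delta_r/r).
\]

Next we replace $\chi_r$ by $\chi_{2r}$. Choose a vector field $Y$ on $S^2$ such that the symmetrization of $\nabla Y$ has the same trace-free part as $S_{2r}$. In our coordinates this is a $\bar\partial$-equation, and the Cauchy transform gives a solution with
\[
 |\nabla^lY|\lesssim r(r+d)^{-1-l}\qquad(l\le2),
\]
where $d$ is the distance from $\omega(x)$. Then $S_{2r}(T,T)=\nabla Y(T,T)+f\,(1-\nu_0^2)$, where $f=\frac12(\tr S_{2r}-\Div Y)$. Apply~\eqref{eq:angular} with $\chi_r-\chi_{2r}$, and apply~\eqref{eq:radial} to $f$ times the compactly supported primitive of $\chi_r-\chi_{2r}$. This gives
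\[
 \Big|\int(\chi_r-\chi_{2r})\,S_{2r}(T,T)\,d\mu\Big|
 \lesssim\frac1r\int_{|t-t(x)|<2r}\frac{|\nu_0|}{r+d}\,d\mu
 \lesssim\Lambda^{1/2}\,\frac{\delta_r}r,
\]
by the Cauchy--Schwarz inequality and the bound on area ratios.

Summing over dyadic $r$, we get $G(s)\le G(R)+o(1)$ whenever $R=2^ls\ll1$. If $R\to0$ slowly enough, then $G(R)\to2m\eps$. But $\lim G(s)$ is bounded below by a positive number independent of $\eps$, a contradiction.
\end{proof}

We now label the sheets of $V$, as in Almgren's Lipschitz approximation \cite[Chapter~3]{Alm00}. A \emph{slice} is the graph of a constant function. By Allard's compactness theorem, for each $\eps'>0$ there is an $\eps>0$ with the following property. Let $Q$ be a small square of radius $s$. Suppose that over $2Q$, an open and closed part of $V$ has mass at most $(m+1)|2Q|$ and satisfies $\int|\nu\times\ee_3|^2d\mu\le4\eps s^2$. Then over $Q$ it is $\eps'$-close at scale $s$, as a measure and as a set, to a finite sum of slices.

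If the corresponding tilt bound also holds for $\frac12Q,\frac14Q,\dots$, then the mass bound reproduces itself and the number of slices does not change. At each step the $j$th slice moves by at most $C\eps'$ times the radius. We call this process \emph{descent}.

At fixed scales $V$ is close to $m$ slices. By Lemma~\ref{flat}(2), descent continues, with $\eps'=o(1)$, down to every radius $\gtrsim s_0$. Let $u_1(q)\le\dots\le u_m(q)$ be the heights of the slices for $Q(q,s_0)$. Every point of $\spt V$ over $q$ has height within $o(s_0)$ of some $u_j(q)$, and
\begin{equation}\label{eq:lip}
 |u_j(q)-u_j(q')|\ll|q-q'|+s_0.
\end{equation}

We say that the $j$th gap is \emph{open} at $q$ if $u_{j+1}(q)-u_j(q)\ge s_0$. The gaps numbered $0$ and $m$ are always open. A set $K=\{j+1,\dots,j+k\}$ is a \emph{cluster} over an open set $D$ if the gaps $j$ and $j+k$ are open throughout $D$. The points over $D$ with height within $s_0/3$ of some $u_l$, $l\in K$, then form an open and closed part $V_K$ of $V$. Thus $V_K$ is stationary. Let $\mu_K$ be the corresponding part of $\mu$, and put
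\[
 E_K(Q,n)=\int_Q|\nu\times n|^2\,d\mu_K,\qquad a_K(Q,n)=\big(E_K(Q,n)/|Q|\big)^{1/2}.
\]
On admissible squares, $a_K\ll1$ and $\mu_K(Q)=(k+o(1))|Q|$.

The point of the next lemma is that the error in~\eqref{eq:bad} is $o(\cE)$, rather than the usual $O(\cE)$.

\begin{lemma}\label{approx}
Let $K$ be a cluster over $D$. There are $1$-Lipschitz functions $U_j$, $j\in K$, and a set $B$ such that the following holds for every admissible $Q=Q((t,\theta),s)$ with $2Q\subset D$. Over $Q\setminus B$, the varifold $V_K$ is the sum of the graphs of the $U_j$. On $Q$ we have $|U_j-u_j|\lesssim s_0$. If $\cE=E_K(2Q,n)+\beta^2(|t|+s)$, then
\begin{gather}
 |B\cap Q|+\mu_K(B\cap Q)+\int_Q|\nu\times n|^3\,d\mu_K\ll\cE,\label{eq:bad}\\
 \int_Q\big(|U_j-\varphi_n|^2+|\nabla(U_j-\varphi_n)|^2\big)\,dt\,d\theta\le C\cE.\label{eq:H1}
\end{gather}
\end{lemma}

\begin{proof}
We consider only points at distance at least $s_0/100$ from $\partial D$. Let $B_\eps$ be the set of centers of squares $Q(q,r)\subset D$ with $E_K(Q(q,r),\ee_3)>\eps r^2$. At a point $q\notin B_\eps$, descent continues indefinitely, and the slices converge to heights $U_j(q)$. Comparison of the slices of overlapping squares shows that the $U_j$ are $C\eps'$-Lipschitz. Off $B_\eps$, the varifold $V_K$ is the sum of their graphs. We take $B=B_\eps$ for one small fixed $\eps$, and we extend the $U_j$ as $1$-Lipschitz functions.

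Now let $\eps$ be any small fixed number. For each $q\in B_\eps\cap\frac32Q$, choose a square as in the definition, with radius more than half the largest possible. By Lemma~\ref{flat}(2), these radii are $o(s_0)$. Select disjoint squares $Q_l$ among them, with radii $r_l$, such that the $5Q_l$ cover $B_\eps\cap\frac32Q$. By descent,
\[
 \mu_K(20Q_l)\le Cr_l^2,\qquad E_K(20Q_l,\ee_3)\le C\eps r_l^2.
\]
Since $n\to\ee_3$, we have $E_K(Q_l,n)\ge\eps r_l^2/3$, so $\sum r_l^2\lesssim\cE$.

By~\eqref{eq:good}, $\int_{2Q}\nu_0^2\,d\mu\lesssim\Lambda^{-4}\cE$. By the maximal inequality, the $Q_l$ with $\int_{20Q_l}\nu_0^2\,d\mu>r_l^2/\Lambda$ have total area $o(\cE)$. For any sequence of the other $Q_l$, the part of $V_K$ over $20Q_l$, dilated by $1/r_l$ about any of its points, subconverges to the product of a line with a stationary integral $1$-varifold.

Fix $\eps''>0$. If $\eps$ is small enough, Lemma~\ref{flat}(1) shows that these products have tilt less than $\eps''/2$ over $6Q_l$. So the part over $5Q_l$ where $|\nu\times\ee_3|>\eps''$ has measure $o(r_l^2)$. Off $B_\eps$, the tilt is less than $\eps''$ almost everywhere. Hence the part of $V_K$ over $\frac32Q$ where $|\nu\times\ee_3|>\eps''$ has measure $o(\cE)$, for every fixed $\eps''$.

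This bounds the integral in~\eqref{eq:bad}. It also bounds the other two terms. Indeed, for the $\eps$ defining $B$ and for small $\eps''$, that part has measure $\gtrsim r_l^2$ over each $Q_l$. In particular $B$ contains no square of radius $\asymp s_0$, so $|U_j-u_j|\lesssim s_0$ on $B$ as well as off $B$.

Finally, off $B$ we have $|U_j-\varphi_n|\le C|\omega\cdot n|\le C(|\nu_0|+|\nu\times n|)$. The gradient of a graph is a smooth function of $\omega$ and $\nu$, so $\nabla(U_j-\varphi_n)$ obeys the same bound. This gives~\eqref{eq:H1}.
\end{proof}

\begin{lemma}\label{equi}
Let $Q=Q((t,\theta),s)$ be admissible, and let $K$ be a cluster over $4Q$. If $Q',Q''\subset Q$ are squares of radius $\gtrsim s$, then
\[
 |a_K(Q',n)^2-a_K(Q'',n)^2|\ll a_K(4Q,n)^2+\beta^2(|t|+s)/s^2.
\]
\end{lemma}

\begin{proof}
This is trivial if $s\lesssim s_0$. Otherwise, by~\eqref{eq:lip}, we can split $K$ at its gaps of size $\gtrsim s$. So we may assume that the heights in $V_K$ differ by $o(s)$. Apply Lemma~\ref{approx} to $2Q$, with the corresponding $\cE$. Rewrite the graphs as Cartesian graphs of functions $z_j(\xi)$, $\xi\in n^\perp$. Put
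\[
 H=\sum\nabla z_j\otimes\nabla z_j,\qquad e=\tr H,\qquad f=\tfrac12\sum z_j^2.
\]
By~\eqref{eq:bad}, the projection of $|\nu\times n|^2\|V_K\|$ to $n^\perp$ differs from $e\,d\xi$ by a measure of mass $o(\cE)$. Test stationarity with a field $Y(\xi)$ parallel to $n^\perp$, and with the field $\phi(\xi)(x\cdot n)n$. Using~\eqref{eq:bad} again, we get
\begin{align}
 \int(2H-eI):DY&=o(\cE)\sup|DY|,\label{eq:inner}\\
 \int(e\phi+\nabla f\cdot\nabla\phi)&=o(\cE)\big(\sup|\phi|+h\sup|\nabla\phi|\big),\label{eq:outer}
\end{align}
where $h\lesssim1$ bounds $|x\cdot n|$ on $V_K$ and on the graphs. By~\eqref{eq:good} and~\eqref{eq:bad}, $\int|\xi\cdot\nabla z_j-z_j|^2\ll\cE$. Therefore
\begin{equation}\label{eq:Hxi}
 \int|H\xi-\nabla f|\ll\cE.
\end{equation}

Take $Y=\phi\,\xi$ in~\eqref{eq:inner}. Up to errors $o(\cE)\sup|\nabla\phi|$, we find
\[
 \int e\,\xi\cdot\nabla\phi=2\int\nabla f\cdot\nabla\phi=-2\int e\phi,
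\]
that is, $\int e\Div(\phi\,\xi)=0$. Next take $Y=\phi J\xi$, where $J$ is rotation by $\pi/2$. Since $2H-eI$ anticommutes with $J$, up to the same errors we have
\[
 \int e\Div(\phi J\xi)=2\int J\nabla f\cdot\nabla\phi=0.
\]
Because $|\xi|\asymp1$, every test field is a sum of two such fields. Thus, after rescaling by $1/s$, every weak limit of $e\,d\xi/\cE$ is a constant multiple of Lebesgue measure. In that limit, the projection to $n^\perp$ agrees with the projection along meridians. The lemma follows.
\end{proof}

\begin{lemma}\label{harnack}
Let $Q$ be a square of radius $\sigma\gtrsim\eta^2$ on which $|t|\lesssim\sigma$. Let $K$ be a cluster over $2Q$, and put $a=a_K(Q,n)$. If $Q'\subset2Q$ is a square whose radius and distance from $\partial(2Q)$ are $\gtrsim\sigma$, then
\begin{equation}\label{eq:harnack}
 |a_K(Q',n)-a|\ll a+\eta/\sqrt\sigma.
\end{equation}
For $j\in K$ and $q,q'\in\frac12Q$, the function $v_j=u_j-\varphi_n$ satisfies
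\begin{equation}\label{eq:holder}
 |v_j(q)-v_j(q')|\le Ca\sqrt{\sigma|q-q'|}+O(\eta\sqrt\sigma),\qquad |v_j(q)|\lesssim a+\eta/\sqrt\sigma.
\end{equation}
\end{lemma}

\begin{proof}
The assertions are trivial unless $\sigma\gg\eta^2$. Put $A(Q')=a_K(Q',n)^2+\eta^2/\sigma$. For $q\in2Q$, let $d(q)$ be the distance to $\partial(2Q)$, and let $Q_q$ be the square with center $q$ and radius $s(q)=d(q)^2/(200\sigma)$. Choose $q$ to maximize
\[
 A(Q_q)\,e^{-\sigma/d(q)}
\]
up to a factor $1+o(1)$. Since $\delta^2\lesssim A(Q_q)\lesssim s(q)^{-2}$, we have $\sigma/d(q)\lesssim\Lambda$. So $s=s(q)\gtrsim\sigma/\Lambda^2$. Hence $Q_q$ is admissible, and $\beta^2\sigma/s^2\lesssim\eta^2/\sigma$.

On $Q(q,12s)$, the weight and the radius function vary by bounded factors, so $A(Q(q,12s))\lesssim A(Q_q)$. Lemma~\ref{equi} then gives $A(Q_{q'})=(1+o(1))A(Q_q)$ for $q'\in Q_q$. If $d(q)\le\sigma$, moving $q$ toward the center would increase the weight by a definite factor, contradicting the choice of $q$. So $d(q)>\sigma$. Consequently $A(Q')\lesssim A(Q_q)$ for every $Q'$ as in the statement. Applying Lemma~\ref{equi} along finite chains of squares gives~\eqref{eq:harnack}.

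Now let $q\in\frac12Q$ and $\beta\sqrt\sigma\lesssim s\le\sigma/2$. Lemma~\ref{equi} gives
\[
 E_K(Q(q,s/20),n)\le\tfrac1{20}E_K(Q(q,s),n)+O(\beta^2\sigma).
\]
By iteration, $E_K(Q(q,s),n)\le Ca^2\sigma s+O(\beta^2\sigma)$. By~\eqref{eq:H1} and the Poincar\'e inequality, the means of $U_j-\varphi_n$ over neighboring squares of radius comparable to $s$ differ by at most $Ca\sqrt{\sigma s}+O(\beta\sqrt\sigma)$. When $s\asymp\beta\sqrt\sigma$, the mean differs from $v_j(q)$ by $O(\beta\sqrt\sigma)$. Summing over the $O(\Lambda)$ dyadic scales gives the first part of~\eqref{eq:holder}. The second part then follows from~\eqref{eq:H1}.
\end{proof}

The next lemma says that a thin cluster with significant internal tilt fans out into smaller clusters.

\begin{lemma}[Fan Lemma]\label{fan}
Let $\eta^2\lesssim s\ll1$, fix $c\in(0,\frac12]$, and put $Q_N=Q((0,Ns),cNs/4)$. Suppose that $K$ is a cluster over sets whose dilates by $1/s$ exhaust a domain $D_\infty$, which is either the plane or the sector $\{|t|<c\theta\}$. Suppose that
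\[
 a_0:=\min_n a_K(Q_1,n)\gg\eta/\sqrt s,
\]
and that the gaps inside $K$ are $O(a_0s)$ at $(0,s)$. Then there are $n$ and $a\asymp a_0$ such that the rescaled functions $(u_j-\varphi_n)/(as)$, $j\in K$, converge locally uniformly on $D_\infty$ to functions $w_j(\theta)$. Furthermore:
\begin{enumerate}
\item If $D_\infty$ is the plane, and if $K'\subset K$ is a cluster over sets whose dilates exhaust a strip $\{|t|<c'\}$, then $\sum_{j\in K'}w_j$ is affine.
\item Along some sequence of fixed numbers $N\to\infty$, we have $w_j(N\theta)/N\to b_j\theta$ for $\theta>0$, where $j\mapsto b_j$ is nondecreasing and not constant.
\item Let $K_l$ be the level sets of $j\mapsto b_j$. There are unit vectors $n_l$ such that $\varphi_{n_l}-\varphi_n=(b_j+o(1))\,a\sin\theta$ for $j\in K_l$ and $|\theta|\le1$. Given $\eps>0$, for each large $N$ in the sequence, $K_l$ is a cluster over $2Q_N$,
\[
 a_{K_l}(Q_N,n_l)\le\eps a,
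\]
and $|u_j-\varphi_{n_l}|\le\eps aNs$ on $\{0\}\times[Ns/2,2Ns]$ for $j\in K_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:holder}, we can move the minimizing $n$ by $O(a_0)$ so that $\varphi_n=u_j$ at $(0,s)$ for some $j\in K$. Then $a:=a_K(Q_1,n)\asymp a_0$. By Lemma~\ref{harnack}, the rescaled functions subconverge locally uniformly, and $a_K(Q',n)/a\to1$ for each square $Q'$ corresponding to a fixed square compactly contained in $D_\infty$.

In the notation of the proof of Lemma~\ref{equi}, the rescaled functions $z_j/(as)$ converge to the $w_j$, locally uniformly and weakly in $W^{1,2}_{\rm loc}$, and $e/a^2$ converges weakly to $1$. Since $z_j\ll a$, the bound on $\xi\cdot\nabla z_j-z_j$ shows that $w=(w_j)$ is independent of $t$. Lower semicontinuity, and~\eqref{eq:outer} with $h\ll s$, give
\[
 |w'|\le1,\qquad(|w|^2)''=2.
\]
Testing $V_{K'}$ with the fields $\phi(\xi)n$ shows that $\sum_{K'}w_j$ is harmonic on the strip. This proves (1).

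A subsequential limit $w_\infty$ of $w(N\theta)/N$ is $1$-Lipschitz and has $|w_\infty|=\theta$ for $\theta>0$. So $w_\infty=\theta b$ there, where $b$ is a unit vector with nondecreasing entries. Obtain $n_l$ by rotating $n^\perp$ through the angle $ab_j$ about its ray of longitude $0$. Expanding the squares and using~\eqref{eq:bad}, we find for fixed large $N$ that
\[
 a^{-2}\sum_l a_{K_l}(Q_N,n_l)^2\to2-2\,b\cdot\overline{w'},
\]
where the bar denotes the mean over the rescaled $Q_N$. The right side tends to $0$ as $N\to\infty$. The rest of (3) follows from uniform convergence.

If $b$ were constant, then (3) and~\eqref{eq:harnack} would give $a_0\le2\eps a$ for every fixed $\eps$. This contradicts $a\asymp a_0$.
\end{proof}

\section{Cutting into Straight Pieces}\label{pieces}

Let $I$ be an interval of longitudes with $|I|\le1/10$, and let $\rho_I(\theta)$ be the distance from $\theta$ to its endpoints. We say that a gap is open \emph{along} $I$, or that $K$ is a cluster \emph{along} $I$, if this is so over the diamond $\{|t|<c\rho_I(\theta)\}$ for some fixed $c\in(0,\frac12]$.

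The \emph{Whitney squares} of $I$ are the squares $Q((0,\theta),c\rho_I(\theta)/4)$ with $\rho_I(\theta)\gtrsim\eta^2$. We write $a_K(\theta,n)$ for the value of $a_K$ on such a square. By~\eqref{eq:harnack}, the choice of $c$ is immaterial in what follows. We abbreviate $u_j(0,\theta)$ to $u_j(\theta)$.

Let $K$ be a cluster along $I$, where $|I|\gtrsim\eta^2$, and let $a$ be the value of $a_K(\cdot,n)$ at the midpoint. Iterating~\eqref{eq:harnack} toward the endpoints gives
\begin{equation}\label{eq:whitney}
 a_K(\theta,n)\sqrt{\rho_I(\theta)}\le2a\sqrt{|I|}+O(\eta).
\end{equation}
Sum~\eqref{eq:holder} over Whitney squares, and use~\eqref{eq:lip} within $\eta^2$ of the endpoints. For $j\in K$, $v_j=u_j-\varphi_n$, and $\theta,\theta'\in I$, we get
\begin{equation}\label{eq:diamond}
 |v_j(\theta)-v_j(\theta')|\le Ca\sqrt{|I|\,|\theta-\theta'|}+O\big(\eta\sqrt{|I|}\big).
\end{equation}
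The constant $C$ does not depend on $c$, because each square contributes $Ca_K$ times its radius to the main term.

Let $\zeta\ge\eta$. A cluster along $I$ is \emph{$\zeta$-straight} if $|I|\lesssim\zeta^2$, or if $a\lesssim\zeta/\sqrt{|I|}$ for some $n$. Straightness passes to subintervals, by~\eqref{eq:whitney} and by iteration of~\eqref{eq:harnack} on concentric squares.

The next lemma shows that a gap which is wide at $t=0$ is not bridged by necks nearby.

\begin{lemma}[Separation Lemma]\label{separation}
If $u_{j+1}-u_j\gg\eta\sqrt{\rho_I}+\eta^2$ uniformly on $\{0\}\times I$, then the $j$th gap is open along $I$.
\end{lemma}

\begin{proof}
Let $s(\theta)$ be the largest $s\le1$ such that the gap is open at $(t,\theta)$ for $|t|<s$. By~\eqref{eq:lip}, $s(\theta)\ge\eta^2$. Suppose that $\inf s/\rho_I\to0$. After a rotation, the ratio at $\theta=0$ is at most twice the infimum. Put $s=s(0)\ll\rho_I(0)$. Then the gap is open on the strip
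\[
 |t|<s/4,\qquad|\theta|<\rho_I(0)/2,
\]
but it is not open at some point $(t,0)$ with $|t|\le2s$.

Let $K$ be a minimal set containing $j$ and $j+1$ that, along a subsequence, is a cluster over sets whose dilates by $1/s$ exhaust the plane. Define $a_0$ as in Lemma~\ref{fan}. By Lemma~\ref{harnack}, each gap inside $K$ varies by $O(a_0s+\eta\sqrt s)$ within distance $O(s)$ of the origin. The $j$th gap varies by much more than $\eta\sqrt s$. Hence $a_0\gg\eta/\sqrt s$, and the $j$th gap is $O(a_0s)$. The other gaps inside $K$ are $O(a_0s)$ by minimality.

Thus Lemma~\ref{fan} applies. Let $K^+$ and $K^-$ be the parts of $K$ above and below the $j$th gap. By part (1), the mean of $w$ over $K^+$ minus its mean over $K^-$ is affine on $\RR$. It is nonnegative, so it is constant. Hence $b$ has the same mean over $K^+$ as over $K^-$. This is impossible, since $b$ is nondecreasing and not constant.
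\end{proof}

\begin{theorem}\label{decomposition}
Let $K$ be a cluster along $I$ with $k$ elements, and put $\eta_k=\Lambda^k\eta$. Then, along a subsequence, $I$ can be cut into a fixed number of intervals along each of which $K$ is a disjoint union of $\eta_k$-straight clusters.
\end{theorem}

\begin{proof}
We first note that such a decomposition lets us compare tilts across many scales.

\begin{claim}\label{conserve}
Suppose that the conclusion holds for $K$ and $I=[0,\ell]$. If $\eta^2\lesssim\theta\le\ell/2$, then for every $n$,
\[
 a_K(\ell/2,n)\le(1+o(1))\,a_K(\theta,n)+O(\eta_k/\sqrt\theta).
\]
\end{claim}

To see this, cut $[\theta,\ell/2]$ at the division points, and consider one of the resulting intervals $[\theta_1,\theta_2]$. If $\theta_2\lesssim\theta_1$, use~\eqref{eq:harnack}. Otherwise, \eqref{eq:harnack} compares $\theta_1$ with $2\theta_1$, and $\theta_2/2$ with $\theta_2$. At both $2\theta_1$ and $\theta_2/2$, straightness and~\eqref{eq:whitney} give
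\[
 a_K(\cdot,n)=(1+o(1))\Big(\sum_{j\in K}|n_j\times n|^2\Big)^{1/2}+O(\eta_k/\sqrt\theta),
\]
where $n_j$ is the vector associated with the straight cluster containing $j$. The number of steps is bounded, so the claim follows.

We now prove the theorem by induction on $k$. Let $h=u_{\max K}-u_{\min K}$. Cutting $I$ at a point where $h$ is nearly least, we may assume by symmetry that $I=[0,\ell]$ and that $h\ge h(0)-\eta^2$ on $I$. We may also assume that $\ell\gg\eta_k^2$.

Put $a_*(\theta)=\min_na_K(\theta,n)$. Let $s$ be the supremum of the $\theta\in[\eta_k^2,\ell/2]$ such that
\[
 a_*(\theta)\,\theta\le h(0)+\eta_k\sqrt\theta.
\]
(The inequality holds at $\eta_k^2$, because $a_*\ll1$.) By~\eqref{eq:harnack}, $a_*(s)s\lesssim h(0)+\eta_k\sqrt s$, and the two sides are comparable if $s\ll\ell$.

\begin{claim}\label{core}
The conclusion holds on every interval $[0,s']\subset I$ with $s'\asymp s$.
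\end{claim}

If $h(0)\lesssim\eta_k\sqrt s$, then $K$ is $\eta_k$-straight along that interval. So suppose that $h(0)\gg\eta_k\sqrt s$. Divide the gaps inside $K$ by $h(0)$, and regard them as functions of $\theta/s'\in[0,1]$. By~\eqref{eq:diamond}, they subconverge uniformly to continuous functions whose sum is at least $1$. We can therefore cut $[0,s']$ into a fixed number of intervals, on each of which one of the gaps is $\gtrsim h(0)$. Along each of them, Lemma~\ref{separation} splits $K$ into two smaller clusters. The inductive hypothesis proves the claim.

It remains to treat the case $s\ll\ell$. Then $a_*(s)\gtrsim\eta_k/\sqrt s$, and $h(s)\lesssim a_*(s)s$ by~\eqref{eq:diamond} on $[0,2s]$. So Lemma~\ref{fan} applies. It gives $a$, $b$, and at least two sets $K_l$. In particular, this case does not occur if $k=1$.

Let $d>0$ be the least difference between distinct entries of $b$. Fix $\eps$ much smaller than $d$, and fix $N$ as in Lemma~\ref{fan}(3). Let $J=[Ns/2,\theta_*]$ be the largest subinterval of $I$ with that left endpoint such that, in its interior, the gaps between the $K_l$ are at least $da\theta/2$. Then $\theta_*\ge2Ns$.

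On $J$ we have $a\theta\gtrsim\eta_k\sqrt\theta$, so each $K_l$ is a cluster along $J$ by Lemma~\ref{separation}. By induction, the conclusion of the theorem holds for $K_l$ and $J$. Claim~\ref{conserve} then shows that at the midpoint of $J$,
\[
 a_{K_l}(\cdot,n_l)\le(1+o(1))\eps a+O(\eta_{k-1}/\sqrt s)\le2\eps a.
\]
By~\eqref{eq:diamond}, $|u_j-\varphi_{n_l}|\le C\eps a\theta_*$ at $\theta_*$ for $j\in K_l$. So the gaps between the $K_l$ are at least $\frac34da\theta_*$ there. By~\eqref{eq:lip} and the maximality of $J$, we must have $\theta_*=\ell$.

Thus the conclusion holds on $[Ns/2,\ell]$. Claim~\ref{core} covers the rest of $I$.
\end{proof}

\section{Proof of the \L ojasiewicz Inequality}\label{loj-proof}

Cut the circle of longitudes into $100$ equal arcs, and apply Theorem~\ref{decomposition} to $\{1,\dots,m\}$ on each. Put $\zeta=\eta_m$. We obtain a set $Z$ of division points, of fixed cardinality, such that along each complementary arc $J$ the sheets form $\zeta$-straight clusters.

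For each $j$, join the points of $S^2$ with longitudes $\theta\in Z$ and latitudes $u_j(\theta)$, in cyclic order, by geodesic segments. Let $\Gamma$ be the resulting system of $m$ closed polygons, and let $L(\Gamma)$ be its total length.

Call $J$ \emph{long} if $|J|\gg\zeta^2$, and \emph{short} if $|J|\lesssim\zeta^2$. Let $J$ be long, and let $j$ belong to the straight cluster $K$, with vector $n$. Let $n_j$ be the upward unit normal to the plane of the $j$th edge over $J$. By~\eqref{eq:holder} and~\eqref{eq:diamond}, $|n_j-n|\lesssim\zeta/\sqrt{|J|}$. So~\eqref{eq:whitney} gives
\begin{equation}\label{eq:edge-tilt}
 a_K(\theta,n_j)\lesssim\zeta/\sqrt{\rho_J(\theta)}.
\end{equation}
Applying~\eqref{eq:diamond} to the interval between $\theta$ and the nearer endpoint of $J$, we get
\begin{equation}\label{eq:edge-height}
 |u_j(\theta)-\varphi_{n_j}(\theta)|\lesssim\zeta\sqrt{\rho_J(\theta)}+\zeta^2.
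\end{equation}

\begin{lemma}\label{length}
$|L(\Gamma)-2\pi\Theta(1)|\lesssim\Lambda\zeta^2$.
\end{lemma}

\begin{proof}
Choose a smooth function $\rho(\theta)\asymp\dist(\theta,Z)+\zeta^2$ with $|\rho'|\lesssim1$. Put $f=F(t/\rho(\theta))$, where $F$ increases smoothly from $0$ to $1$ on a sufficiently small fixed interval about $0$. The first variation formula for the field $(1-f)\,x/\max(|x|,1/e)^2$, together with monotonicity, gives
\begin{equation}\label{eq:flux}
 \int\nabla^Vf\cdot\nabla^Vt\;d\|V\|=2\pi\Theta(1)+O(\delta^2).
\end{equation}
The short arcs and the $\zeta^2$-neighborhood of $Z$ contribute $O(\zeta^2)$ to this integral and to $L(\Gamma)$.

Over the rest of a long arc, the support of $\nabla f$ is covered by $O(\Lambda)$ Whitney squares. Apply Lemma~\ref{approx} to each straight cluster over its diamond. By~\eqref{eq:edge-tilt}, on each square we have $\cE\lesssim\zeta^2\rho$, while $|\nabla f|\lesssim1/\rho$. So replacing $V$ by the graphs of the $U_j$ changes the integral by $O(\Lambda\zeta^2)$.

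Let $\cL(U,p)=(\cos^2U+p^2)^{1/2}$ be the Lagrangian for length on $S^2$. On the graph of $U=U_j$, the integrand of~\eqref{eq:flux}, with respect to $dt\,d\theta$, is
\[
 \cL(U,U_\theta)f_t-\cL_p(U,U_\theta)\,U_tf_\theta+O(U_t^2/\rho).
\]
Write $U=\varphi_{n_j}+v$. Let $\cL^0(\theta)$ and $\psi(\theta)$ be the values of $\cL$ and $\cL_p$ along $\varphi_{n_j}$. Since $\varphi_{n_j}$ satisfies the Euler--Lagrange equation, the integrand equals
\[
 \cL^0f_t+\big[(\psi v)_\theta f_t-(\psi v)_tf_\theta\big]+O\big((v^2+|\nabla v|^2)/\rho\big).
\]
The first term integrates to the length of the corresponding part of the edge. The bracket is a Jacobian. It integrates to the difference of the values of $\int\psi vf_t\,dt$ at the two ends, where $|v|\lesssim\zeta^2$ by~\eqref{eq:lip}. By~\eqref{eq:H1}, the last term integrates to $O(\Lambda\zeta^2)$.
\end{proof}

The next definitions make sense for any system of $m$ closed spherical polygons with vertices $\omega_{j,l}$, where $1\le j\le m$ and $l\in\mathbf Z/N$. We require the chords $|\omega_{j,l+1}-\omega_{j,l}|$ to lie in $(0,1]$. The \emph{normal} of an edge is the unit vector in the direction of $\omega_{j,l}\times\omega_{j,l+1}$. At a vertex $v=(j,l)$, let $F_v$ be the normal of the incoming edge minus that of the outgoing edge.

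For a set $A$ of vertices, let $\rho(A)$ be the least chord of an edge with exactly one end in $A$, or $1$ if there is none. Let $h(A)\in[0,\infty]$ be the infimum of $|\omega_{j,l}-\omega_{j',l}|$ over $(j,l)\in A$ and $(j',l)\notin A$. The system is \emph{$\kappa$-balanced} if
\begin{equation}\label{eq:balanced}
 \Big|\sum_{v\in A}F_v\Big|\le\frac{\kappa}{\sqrt{\rho(A)}}+\frac{\kappa^2}{h(A)}\qquad\text{for every $A$ with $h(A)>0$}.
\end{equation}

\begin{lemma}\label{balance}
The system $\Gamma$ is $\Lambda\zeta$-balanced.
\end{lemma}

\begin{proof}
Given $A$, put $\rho=\min\{\rho(A),\,h(A)^2/(\Lambda\zeta)^2\}$. It suffices to show that
\[
 \Big|\sum_{v\in A}F_v\Big|\lesssim\Lambda^{1/2}\zeta/\sqrt\rho.
\]
This is trivial unless $\rho\gg\Lambda\zeta^2$. Choose $\sigma=\rho\Lambda^{-\alpha}$, with $\alpha\in(0,1)$ fixed, so that each distance between points of $Z$ is either $\ll\sigma$ or $\gg\sigma$. Then $\sigma\gg\zeta^2$, and $Z$ falls into groups of diameter $o(\sigma)$. Consider one group, and rotate so that it contains $0$.

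The edges within the group are much shorter than $\rho(A)$. So the part of $A$ over the group consists of all the vertices whose label $j$ lies in some set $S$. Let $K$ be a maximal interval in $S$. The sum of the $F_v$ over the corresponding vertices is $\sum_{j\in K}(n_j^--n_j^+)$, where $n_j^\mp$ are the normals over the long arcs before and after the group. It suffices to prove that
\begin{equation}\label{eq:torque}
 \Big|\sum_{j\in K}(n_j^--n_j^+)\Big|\lesssim\zeta/\sqrt\sigma.
\end{equation}

At the points of the group, the gaps bounding $K$ are at least $h(A)\gg\zeta\sqrt\sigma$. At all points of $Z$ they are nonnegative. Along a geodesic segment, $\tan\varphi$ is a positive linear combination of its values at the endpoints, with coefficients depending only on the longitudes. It follows from~\eqref{eq:edge-height} and~\eqref{eq:lip} that those gaps are $\gtrsim h(A)$ on $[-4\sigma,4\sigma]$. By Lemma~\ref{separation}, $K$ is a cluster over a rectangle $|t|<c\sigma$, $|\theta|<2\sigma$. We may take $c$ small.

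Apply~\eqref{eq:angular} to $V_K$, with $Y=\psi(\theta)\,\ee\times\omega$. Here $\ee$ is a unit vector, $\chi$ and $\psi$ are cutoff functions for the sides of the rectangle at scale $\sigma$, and $\psi=1$ on $[-\sigma,\sigma]$. Since $\ee\times\omega$ is a Killing field,
\[
 \nabla Y(T,T)=(T\cdot\nabla\psi)\big(\ee\cdot\nu+O(|\nu_0|)\big).
\]
So~\eqref{eq:good} gives
\[
 \int\chi\,(T\cdot\nabla\psi)\,\nu\;d\mu_K=O(\delta\sqrt\sigma).
\]
On a graph with upward normal, $(T\cdot\nabla\theta)\,d\mu=dt\,d\theta$. The support of $\chi\psi'$ is covered by boundedly many Whitney squares of the two long arcs, and there $K$ is the union of its intersections with the straight clusters. By Lemma~\ref{approx} and~\eqref{eq:edge-tilt}, the integral therefore equals
\[
 \Big(\int\chi\,dt\Big)\sum_{j\in K}(n_j^--n_j^+)+O(\zeta\sqrt\sigma).
\]
Since $\int\chi\,dt\asymp\sigma$, this proves~\eqref{eq:torque}.
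\end{proof}

\begin{proof}[Proof of Theorem~\ref{loj}]
Put $\kappa=\Lambda\zeta=\Lambda^{m+5}\delta$. By Lemmas~\ref{length} and~\ref{balance}, $L(\Gamma)\to2\pi m$ and $\Gamma$ is $\kappa$-balanced. The number of vertices is fixed. So Theorem~\ref{polygon} in the appendix gives a fixed $\gamma\in(0,1)$ with $|L(\Gamma)-2\pi m|\lesssim\kappa^{1+\gamma}$. Using Lemma~\ref{length} again, we get
\[
 |\Theta(1)-m|\lesssim\kappa^{1+\gamma}\ll\delta^{1+\gamma/2}.
\]
This contradicts~\eqref{eq:false}.
\end{proof}

\section{Appendix}

We use two standard facts about bounded subanalytic sets (see~\cite{BM88}). First, a function of one variable with bounded subanalytic graph has a Puiseux expansion at $0+$. Second, each point in the closure of such a set is the initial point of an analytic arc that otherwise lies in the set. The proof below is modeled on curve selection proofs of the gradient inequality, as in~\cite{Kur98}.

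\begin{theorem}\label{polygon}
Given $m$, $N$ and $L_0$, there are $\eps,\gamma\in(0,1)$ and $C<\infty$ with the following property. If $\Gamma$ is a $\kappa$-balanced system of $m$ closed $N$-gons, with $0<\kappa\le1$ and $|L(\Gamma)-L_0|<\eps$, then
\[
 |L(\Gamma)-L_0|\le C\kappa^{1+\gamma}.
\]
\end{theorem}

\begin{proof}
The set of pairs $(\Gamma,\kappa)$ satisfying~\eqref{eq:balanced} is semialgebraic, and $L$ is Lipschitz and subanalytic on $(S^2)^{mN}$. Let $\kappa_*(s)$ be the infimum of $\kappa$ over such pairs with $|L(\Gamma)-L_0|=s$, or $1$ if there are none. If $\kappa_*(s)\ge cs^\alpha$ for small $s$, with $c>0$ and $\alpha<1$, we are done.

Otherwise the Puiseux expansion shows that $\kappa_*(s)<Cs$ for small $s$. There is then an analytic arc $(\Gamma(\tau),\kappa(\tau))$, $\tau\ge0$, with $L(\Gamma(0))=L_0$, such that for $\tau>0$ the system $\Gamma$ is $\kappa$-balanced and
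\[
 0<\kappa<Cf,\qquad\text{where } f(\tau)=|L(\Gamma(\tau))-L_0|.
\]

Put $\Omega_v=\omega_v\times\dot\omega_v$. The first variation of length is $\dot L=\sum_vF_v\cdot\Omega_v$. By analyticity, for small $\tau>0$ and any two vertices,
\begin{equation}\label{eq:Omega}
 |\Omega_v-\Omega_{v'}|\le C\min\{1,\;|\omega_v-\omega_{v'}|/\tau\}.
\end{equation}
Fix $\tau$ and one of the three coordinates, and order the vertices by that coordinate of $\Omega_v$. We have $\sum_vF_v=0$. So summation by parts bounds the contribution of that coordinate to $|\dot L|$ by a sum of terms $d\,|\sum_{v\in A}F_v|$. Here $A$ is a superlevel set, and $d>0$ is the jump of the coordinate between $A$ and its complement. By~\eqref{eq:Omega},
\[
 d\le C\min\{1,\;\rho(A)/\tau,\;h(A)/\tau\}.
\]
In particular $h(A)>0$ and $d\le C\sqrt{\rho(A)/\tau}$. Hence~\eqref{eq:balanced} gives
\[
 |\dot f|\le C\big(\kappa\tau^{-1/2}+\kappa^2\tau^{-1}\big)\le Cf\tau^{-1/2},
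\]
where we used $\kappa\le Cf\le C\tau$. Since $f(0)=0$, Gronwall's inequality gives $f\equiv0$ near $0$. This contradicts $0<\kappa<Cf$.
\end{proof}

\end{document}
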